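\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\cM{\mathcal M}\def\cA{\mathcal A}\def\cQ{\mathcal Q}\def\cZ{\mathcal Z}
\def\fN{\mathfrak N}\def\fM{\mathfrak M}
\def\bdel{{\boldsymbol\delta}}\def\delp{\bdel^{\times}}
\def\RH{\rho_{\mathrm{RH}}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\cov}{cov}

\begin{document}
\title[Rational Points at and below the Critical Scale]{Rational Points in Non-Isotropic Neighborhoods of Manifolds, at and below the Critical Scale}
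\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cM$ be a smooth manifold of dimension $n$ and codimension $R$ whose Hessian has rank at least $5R-2$ in every normal direction. We count rational points with denominator of size $Q$ in a $\delta_1/Q\times\dots\times\delta_R/Q$ neighborhood of $\cM$, and prove an asymptotic formula with a power saving for $\min\delta_r\geq Q^{-1-c}$. This range passes the scale $1/Q$ at which the probabilistic heuristic breaks down, and the formula has a term for each rational quadratic form of small height. We deduce the optimal bound $O(Q^{n+1}\prod(\delta_r+1/Q))$, with no logarithmic loss, and show that rational quadrics are the only obstruction to the heuristic at the scale $1/Q$. These results improve the main theorem of Srivastava and its refinement by Hickman, Srivastava and Wright. Under the curvature condition of those papers, we also show that the bound fails whenever $n\leq 4R-4$. For $R\geq2$ this decides its validity for all but five pairs $(n,R)$.
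\end{abstract}
\maketitle

\section{Introduction}

We study the number of rational points in a very thin neighborhood of a curved manifold, with a separate width for each normal direction. Let $U\subset\R^n$ be open, let $f=(f_1,\dots,f_R):U\to\R^R$ be smooth, and let $\cM$ be the graph of $f$. Fix a nonzero weight $w\in C_c^\infty(U)$ with $w\geq0$. For $Q\geq1$ and $\bdel\in[0,1/2)^R$, put
\[
\fN(Q,\bdel):=\sum_{\substack{a\in\Z^n,\ 1\leq q\leq Q\\ \|qf_r(a/q)\|\leq\delta_r\ (1\leq r\leq R)}}w\Big(\frac aq\Big),
\qquad
\fN_0(Q,\bdel):=\frac{2^R\hat w(0)}{n+1}\,\delp Q^{n+1},
\]
where $\delp:=\delta_1\cdots\delta_R$. The second quantity is the probabilistic prediction for the first. We write $\delta_{\min}:=\min_r\delta_r$.

For equal widths, the problem was treated by Huxley \cite{Hux} and Vaughan--Velani \cite{VV} for planar curves, and by Huang \cite{Hua} for hypersurfaces. Beresnevich \cite{Ber} proved lower bounds for all analytic nondegenerate manifolds. In higher codimension, Schindler and Yamagishi \cite{SY} introduced the curvature condition
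\begin{equation}\label{CC}\tag{CC}
\det\big(\theta\cdot f''(x)\big)\neq0\qquad(x\in U,\ \theta\in\R^R\setminus\{0\}),
\end{equation}
and confirmed the prediction for $\delta\geq Q^{-n/(n+2R-2)+\epsilon}$. Munkelt \cite{Mun} allowed the rank to drop by one. The non-isotropic problem is due to Srivastava \cite[Theorem 1.9]{Sri}. Her estimate was refined by Hickman, Srivastava and Wright \cite[Theorem 3.1]{HSW} to
\begin{equation}\label{HSW}
\fN(Q,\bdel)\ll\delp Q^{n+1}+\delp\delta_{\min}^{-R}\,Q^{n+1-\frac{(n+2)R}{n+2R}+\epsilon}.
\end{equation}
This has the predicted size when $\delta_{\min}\geq Q^{-(n+2)/(n+2R)+\epsilon}$.

The prediction cannot hold in general below $\delta_{\min}=1/Q$. Indeed, if $\cM$ lies on a rational quadric, then all the points counted for $\max\delta_r=o(1/Q)$ lie on that quadric. We call $1/Q$ the \emph{critical scale}. Our aim is to describe the count at this scale and beyond it. We assume the

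\smallskip\noindent\textbf{Rank Condition:}
\begin{equation}\label{RC}\tag{RC}
\rank\big(\theta\cdot f''(x)\big)\geq\rho:=5R-2\qquad(x\in U,\ \theta\in\R^R\setminus\{0\}).
\end{equation}

Call $(n,R)$ \emph{admissible} if some $f$ satisfies \eqref{CC}. For $R\geq2$ this means that $n$ is even and $R\leq\RH(n/2)+1$, where $\RH$ is the Radon--Hurwitz function \cite{ALP}. Hence \eqref{CC} implies \eqref{RC} for all but eighteen admissible pairs with $R\geq2$, and for $R=1$, $n\geq3$. Condition \eqref{RC} also allows $n$ to be odd, and $R$ to grow linearly rather than logarithmically with $n$.

\subsection{Main Results}
Our first result holds for all widths.

\begin{theorem}\label{thm bound}
Assume \eqref{RC}. For all $Q\geq1$ and $\bdel\in[0,1/2)^R$,
\begin{equation}\label{bound}
\fN(Q,\bdel)\ll Q^{n+1}\prod_{r=1}^R\Big(\delta_r+\frac1Q\Big).
\end{equation}
Moreover, there is $c=c(n,R)>0$ such that $\fN=\fN_0\big(1+O((Q\delta_{\min})^{-c})\big)$ whenever $\delta_{\min}\geq1/Q$.
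\end{theorem}

The case $R=2$ contains the conjecture of \cite[\S1.3]{HSW}, with no factor $Q^\epsilon$.

To go further, put $d:=n+R+1$, write points of $\R^d$ as $v=(q,a,b)\in\R\times\R^n\times\R^R$, and let $\Phi(x):=(1,x,f(x))$. For a quadratic form $A$ on $\R^d$, let $|A|$ be the largest modulus of its coefficients, and put
\[
\varphi_A:=A\circ\Phi,\qquad |\varphi|_{k,x}:=\max_{|\alpha|\leq k}|\partial^\alpha\varphi(x)|.
\]

\begin{theorem}\label{thm beyond}
Assume \eqref{RC}.
\begin{enumerate}
\item[(i)] Suppose that every rational quadric meets $\cM$ in a null subset of $\cM$. Then for every fixed $\eta_0>0$ we have $\fN\sim\fN_0$ as $Q\to\infty$, uniformly for $\delta_{\min}\geq\eta_0/Q$. If an open piece of $\cM$ lies on a rational quadric, this conclusion fails for suitable $w$.
\item[(ii)] Suppose that for some $k$,
\begin{equation}\label{DC}\tag{DC}
|\varphi_A|_{k,x}\gg|A|^{-k}\quad\text{for all integral $A\neq0$ and all $x\in\operatorname{supp}w$.}
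\end{equation}
Then there is $c>0$ such that $\fN=\fN_0(1+O(Q^{-c}))$ for $\delta_{\min}\geq Q^{-1-c}$.
\end{enumerate}
\end{theorem}

For connected analytic $\cM$, part (i) is a necessary and sufficient condition. By compactness, \eqref{DC} holds if no real quadric has contact of infinite order with $\cM$. For points \emph{on} $\cM$, monotonicity in $\bdel$ gives $\fN(Q,0)=o(Q^{n+1-R})$ under the first hypothesis of (i), and a power saving over $Q^{n+1-R}$ under \eqref{DC}.

Both theorems come from a formula that needs no arithmetic hypothesis. For a rational quadratic form $A$, let $\den A$ be the least common denominator of its coefficients, and put
\[
\hgt A:=\max(\den A,|A|),\qquad S(A):=(\den A)^{-d}\sum_{v\bmod\den A}e(A(v)).
\]
Given $\omega\in C_c^\infty((0,\infty)\times U\times\R^R)$, define
\[
W(v):=\omega\Big(\frac qQ,\frac aq,\frac{b_1-qf_1(a/q)}{\delta_1},\dots,\frac{b_R-qf_R(a/q)}{\delta_R}\Big).
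\]

\begin{theorem}[Main Theorem]\label{thm main}
Assume \eqref{RC}, and let $0<\kappa\leq10^{-5}d^{-4}$. There are $c,N>0$, depending only on $n,R,\kappa$, such that for all $Q\geq1$ and $\bdel\in[Q^{-1-c},1]^R$,
\[
\sum_{v\in\Z^d}W(v)=\sum_{\hgt A\leq Q^\kappa}S(A)\int_{\R^d}W(v)e(-A(v))\,dv+O\big(\|\omega\|_{C^N}\,\delp Q^{n+1-c}\big).
\]
The implied constant depends only on $f$, $\kappa$ and a compact set supporting $\omega$.
\end{theorem}

The term $A=0$ is the probabilistic prediction.

\subsection{An application to Diophantine approximation}
Let $\psi_0,\dots,\psi_R$ be non-increasing functions with $0<\psi_0\leq\psi_r\leq1$. Call $x\in U$ \emph{$\psi$-approximable} if $|qx-a|<\psi_0(q)$ and $|qf_r(x)-b_r|<\psi_r(q)$ for all $r$, for infinitely many $(q,a,b)\in\Z^d$ with $q\geq1$.

\begin{corollary}
Assume \eqref{RC}, and let $s>0$. If $\sum_q q^{n}(\psi_0(q)/q)^s\prod_{r=1}^R(\psi_r(q)+q^{-1})<\infty$, then the $\psi$-approximable points have zero $s$-dimensional Hausdorff measure. If \eqref{DC} holds on $U$, one may replace $q^{-1}$ by $q^{-1-c}$.
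\end{corollary}

\begin{proof}
Work in a compact subset of $U$. By \eqref{bound}, the points approximated with $2^i\leq q<2^{i+1}$ are covered by $O(2^{i(n+1)}\prod_r(\psi_r(2^i)+2^{-i}))$ balls of radius $2^{-i}\psi_0(2^i)$. Apply Cauchy condensation and the Hausdorff--Cantelli lemma. For the last claim use Theorem \ref{thm beyond}(ii) in place of \eqref{bound}.
\end{proof}

\subsection{Novelties and comparison with previous work}
The papers \cite{Hua,SY,Sri,HSW} pass between $\cM$ and its dual. We instead replace $\cM$ by its osculating quadrics on balls of radius $Q^{-2/3}$, and bound the resulting theta sums by the heights of symplectic lattices.

Several of the tools are known. Bounding theta sums by heights goes back to G\"otze \cite{Got} and Buterus--G\"otze--Hille--Margulis \cite{BGHM}; see Kim--Yeon \cite{KY} for systems of forms. Integral inequalities for heights are due to Eskin--Margulis--Mozes \cite{EMM}, and we use weights in the manner of Benoist--Quint \cite{BQ}. Comparing an exponential sum at two frequencies is the repulsion idea of Bentkus--G\"otze \cite{BG}, developed for systems in \cite{Mul,RM}. Lattices attached to tangent boxes appear in \cite{Ber,BY}.

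Three further ingredients let us reach and cross the critical scale.
\begin{itemize}
\item We prove a height inequality in which the base point and the frequency are averaged together (Proposition \ref{prop step}).
\item A large theta sum produces a rational quadratic form, possibly of enormous height. By following the form through all smaller scales, we show that its height is small outside a negligible set (Section \ref{sec minor}).
\item A quadric with fourth order contact is controlled by its normal derivative (Lemma \ref{lem jets}). This makes the sum over $A$ converge uniformly.
\end{itemize}

\subsection{Sharpness}
The bound \eqref{bound} is attained for every shape of neighborhood, and some lower bound on $n$ is necessary.

\begin{theorem}\label{thm sharp}
Let $(n,R)$ be admissible with $n$ even. In each case below there are $f$ satisfying \eqref{CC} and $w$ for which the stated bound holds for large $Q$.
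\begin{enumerate}
\item[(a)] If $R\leq\RH(n/2)$, then $\fN(Q,\bdel)\gg Q^{n+1}\prod_r(\delta_r+1/Q)$ for all $\bdel$.
\item[(b)] If $n=4R-4$, then $\fN(Q,0)\gg Q^{n+1-R}\log\log Q$.
\item[(c)] If $n<4R-4$, so that $3n/4>n+1-R$, then $\fN(Q,0)\gg Q^{3n/4}/\log Q$.
\end{enumerate}
\end{theorem}

The case $n=R=2$ of (c) is from \cite{HSW}. Thus \eqref{bound} is false for thirteen of the eighteen pairs mentioned above. We cannot decide it for the other five:
\[
(6,2),\quad(12,3),\quad(16,4),\quad(32,7),\quad(32,8).
\]
We prove no new upper bound for these eighteen pairs. The examples suggest that under \eqref{CC} the best exponent in the isotropic error term is $\max(n+1-R,3n/4)$.

\begin{remark}
In the arXiv version of \cite{Sri}, the main estimate reduces to $Q^{\Theta+\epsilon}$ as soon as two widths tend to zero. For $(n,R)=(16,3)$ one has $\Theta<15$, which conflicts with (a) when $\delta_3\asymp1$. For $R\geq3$ we therefore take \eqref{HSW} as the point of comparison.
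\end{remark}

\subsection{Outline of the paper}
Section \ref{sec prelim} collects the tools. Section \ref{sec overview} deduces Theorem \ref{thm main} from a minor arc estimate and states two propositions behind it. These three propositions are proved in Sections \ref{sec minor}--\ref{sec step}. Theorems \ref{thm bound} and \ref{thm beyond} are proved in Section \ref{sec series}, and Theorem \ref{thm sharp} in Section \ref{sec sharp}.

\subsection{Notation}
We write $e(t)=e^{2\pi it}$, and $\|t\|$ for the distance from $t$ to $\Z$. Products and quotients of two vectors in $\R^R$ are taken coordinatewise, unless a dot is shown. The letter $X$ denotes a compact subset of $U$, and implied constants may depend on $f$ and $X$. Until Section \ref{sec sharp} we assume \eqref{RC}. Thus for $x\in X$ the matrix $\theta\cdot f''(x)$ has $\rho$ eigenvalues of modulus $\gg|\theta|$. We may always take $Q$ to be large.

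\section{Preliminaries}\label{sec prelim}

\subsection{Sublevel Sets}
\begin{lemma}\label{lem rank}
Let $\Xi(z)$ be a smooth family of linear maps from $\R^m$ to a Euclidean space, with $z$ in a closed cube. Suppose that for each unit vector $\pi$, the map $z\mapsto\Xi(z)\pi$ has rank at least $k$ everywhere. Then $\lambda(z):=\min_{|\pi|=1}|\Xi(z)\pi|$ satisfies $\int\lambda^{-a}\,dz\ll1$ for $0\leq a<k-m+1$. The bound is uniform under $C^1$-small perturbations of $\Xi$.
\end{lemma}

\begin{proof}
Locally, $k$ components of $\Xi(z)\pi$ are part of a coordinate system. By compactness, $|\{z:|\Xi(z)\pi|\leq\epsilon\}|\ll\epsilon^k$, uniformly in $\pi$ and in the perturbation. Summing over an $\epsilon$-net of the sphere gives $|\{\lambda\leq\epsilon\}|\ll\epsilon^{k-m+1}$.
\end{proof}

\begin{lemma}\label{lem flat}
Let $Y\geq1$ and $0<\epsilon<1$. Let $\varphi$ have $C^{k+1}$ norm $O(Y)$ on a fixed neighborhood of $X$. Then
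\[
\big|\{x\in X:|\varphi(x)|\leq\epsilon,\ |\varphi|_{k,x}>\epsilon^{3^{-k}}\}\big|\ll_kY\epsilon^{3^{-k}}.
\]
\end{lemma}

\begin{proof}
Put $\epsilon_i=\epsilon^{3^{-i}}$. At a point of the set, take the least $i$ such that a derivative of order $i$ exceeds $\epsilon_i$ in modulus. Then $1\leq i\leq k$, and some derivative $\psi$ of order $i-1$ has $|\psi|\leq\epsilon_i^3$ and $|\partial_j\psi|>\epsilon_i$ for some $j$. Take a grid of side $c_0\epsilon_i/Y$, with $c_0$ small. On the cube containing our point we have $|\partial_j\psi|\geq\epsilon_i/2$. So $|\psi|\leq\epsilon_i^3$ on a proportion $O(Y\epsilon_i)$ of that cube.
\end{proof}

We also use the following standard inequality for positive semidefinite matrices:
\begin{equation}\label{det}
\det(I+P_1+P_2)\leq\det(I+P_1)\det(I+P_2).
\end{equation}

\subsection{Symplectic Lattices}
A \emph{symplectic lattice} is an image $\Gamma$ of $\Z^{2d}$ under $\mathrm{Sp}_{2d}(\R)$. For a subspace $E$ spanned by vectors of $\Gamma$, let $\cov E$ be the covolume of $E\cap\Gamma$ in $E$, with $\cov\{0\}=1$. Let $E^\perp$ be the symplectic complement. Then
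\begin{equation}\label{cov}
\cov(E\cap E')\cov(E+E')\leq\cov E\,\cov E',\qquad\cov E^\perp=\cov E.
\end{equation}
The inequality is \cite[Lemma 5.6]{EMM}, and the identity expresses the self-duality of $\Gamma$. The \emph{height} of $\Gamma$ is $\alpha(\Gamma):=\max_E(\cov E)^{-1}\geq1$. By Minkowski's second theorem, the unit ball about $0$ contains $\asymp\alpha(\Gamma)$ lattice points. Hence every unit ball contains $O(\alpha(\Gamma))$ of them.

\subsection{Adapted Coordinates}
For $x\in U$ we use the linear coordinates
\[
t=q,\qquad u=a-qx,\qquad y=b-qf(x)-f'(x)u
\]
on $\R^d$. The osculating quadrics are the components of $F_x(v):=ty-\frac12f''(x)(u,u)$. In these coordinates, the coefficient of $ty$ in a quadratic form $A$ is
\[
\theta_A(x):=\nabla_bA(\Phi(x))\in\R^R.
\]
For $h\geq1$, let $B_h(x):=\{|t|\leq h^3,\ |u|\leq h,\ |y|\leq h^{-1}\}$. It has volume $\asymp V_h:=h^{n-R+3}$. For a polynomial $P$ put $\|P\|_{x,h}:=\sup_{B_h(x)}|P|$.

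Let $z=(x,\theta)\in U\times\R^R$. Define $g(z)\in\mathrm{Sp}_{2d}(\R)$ by $g(z)(v,k):=(t,u,y,\tau,\zeta,p)$, where $(\tau,\zeta,p)$ are the coefficients of the linear form $k-\nabla(\theta\cdot F_x)(v)$ in the adapted coordinates. Explicitly, for $k=(k_0,k_1,j)$,
\begin{equation}\label{frame}
\tau=k\cdot\Phi(x)-\theta\cdot y,\qquad\zeta=k_1+f'(x)^Tj+(\theta\cdot f''(x))u,\qquad p=j-t\theta.
\end{equation}
The symplectic form pairs $t,u,y$ with $\tau,\zeta,p$ respectively. Put
\[
D_h(t,u,y,\tau,\zeta,p):=(h^{-3}t,h^{-1}u,hy,h^3\tau,h\zeta,h^{-1}p),\qquad
\beta_h(z):=\Big(\frac{\alpha(D_hg(z)\Z^{2d})}{V_h}\Big)^{1/2}.
\]

Call $x$ \emph{$h$-good} if $\|k\|_{x,h}\geq h^{1/10}$ for every nonzero integral linear form $k$, and \emph{$h$-bad} otherwise. If $x$ is $h$-good, then Mahler's transference theorem and reduction theory \cite[Chapter VIII]{Cas} give a basis $v_1,\dots,v_d$ of $\Z^d$ such that, up to bounded dilations,
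\begin{equation}\label{basis}
B_h(x)\ \text{ is }\ \Big\{\sum m_iv_i:|m_i|\leq N_i\Big\},\qquad N_i\gg h^{1/10},\qquad\prod N_i\asymp V_h.
\end{equation}
In particular, each translate of $B_h(x)$ then contains $O(V_h)$ integer points, and
\begin{equation}\label{sep}
\|A\|_{x,h}\gg h^{1/5}/\den A\qquad\text{for every rational quadratic form }A\neq0.
\end{equation}

\begin{lemma}\label{lem bad}
The points of $X$ within $O(h^{-2})$ of an $h$-bad point have measure $O(h^{-8R/5})$.
\end{lemma}

\begin{proof}
We have $\|k\|_{x,h}\asymp h^3|k\cdot\Phi(x)|+h|k_1+f'(x)^Tj|+|j|/h$. If this is $O(h^{1/10})$ with $h$ large and $k\neq0$, then $j\neq0$. So each point in question satisfies $\dist(f'(x)^Tj,\Z^n)\ll h^{-9/10}$ for some $0<|j|\ll h^{11/10}$. Locally, $\rho$ components of $f'(x)^Tj/|j|$ are part of a coordinate system, uniformly in $j$. Hence each $j$ contributes measure $O(h^{-9\rho/10})$. Now use $\rho\geq3R$.
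\end{proof}

\subsection{Weyl Differencing}
For a real quadratic form $P$, let $\mathcal H$ be its Hessian in the variables $(t/h^3,u/h,hy)$, and put $\mathcal D(P):=\det(I+\mathcal H^2)^{1/2}$.

\begin{lemma}\label{lem weyl}
Let $\psi$ be supported in a translate of a bounded dilate of $B_h(x)$, with bounded derivatives up to order $2d+1$ in these variables. Then
\[
\sum_{v\in\Z^d}\psi(v)e(\theta\cdot F_x(v))\ll V_h\beta_h(z),\qquad\int\psi\,e(P)\,dv\ll V_h\mathcal D(P)^{-1/2}.
\]
\end{lemma}

\begin{proof}
Square the sum, and write the two variables as $v'+v$ and $v'$. Then $v$ lies in a bounded dilate of $B_h(x)$, and the phase is linear in $v'$. Poisson summation in $v'$ bounds the square by a constant times
\[
V_h\sum_{(v,k)\in\Z^{2d}}(1+|D_hg(z)(v,k)|)^{-2d-1}\ll V_h^2\beta_h(z)^2.
\]
Similarly the square of the integral is $\ll V_h^2\int_{|v|\ll1}(1+|\mathcal Hv|)^{-2d-1}dv\ll V_h^2/\mathcal D(P)$, as one sees by diagonalizing $\mathcal H$.
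\end{proof}

\section{Overview of the Proof of Theorem \ref{thm main}}\label{sec overview}

Let $0<c\leq\kappa/6$ be a constant to be chosen, and put
\[
H:=Q^{1/3},\qquad Y:=Q^\kappa,\qquad L:=Q^{2c}\leq H^\kappa,\qquad\sigma:=\frac1{100d^2}.
\]
Let $\cA$ be the set of rational quadratic forms of height at most $Y$. Then
\begin{equation}\label{count}
Y\,\#\cA\ll Y^{d^2+d+2}\leq H^{\sigma/100}.
\end{equation}
We write $\lesssim$ for an inequality that holds up to a factor $O(L^C)$, with $C=C(n,R)$.

\begin{proposition}[Minor arcs]\label{prop minor}
Let $\mathfrak m$ be the set of $(x,\theta)\in X\times[-2L,2L]^R$ such that either $x$ is $H$-bad, or $\|A-\theta\cdot F_x\|_{x,H}>H^\sigma/2$ for all $A\in\cA$. There is $c_1=c_1(n,R,\kappa)>0$ such that
\[
H^{2R}\int_{\mathfrak m}\beta_H(z)\,dz\lesssim H^{-c_1}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm main}, assuming Proposition \ref{prop minor}]
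Normalize $\|\omega\|_{C^N}=1$, and let $X$ be a compact neighborhood of the projection of $\operatorname{supp}\omega$ to $U$.

\emph{Step 1: localization.} Put $\boldsymbol\eta:=Q\bdel$, $\delta_r':=\max(\delta_r,1/H)$ and $F(v):=q(b-qf(a/q))$. Let $\tilde\omega$ be the Fourier transform of $\omega(t,x,y/t)$ in $y$. Choose $\chi\in C_c^\infty(\R^n)$ with integral $1$. On the support of $W(v)\chi(H^2(a/q-x))$, the adapted coordinates satisfy $t\asymp H^3$, $|u|\ll H$ and $|y_r|\ll\delta_r'$. Choose $\chi_1\in C_c^\infty(\R^R)$ so that $\chi_1(y/\bdel')=1$ there. Fourier inversion gives
\[
W(v)=H^{2n}Q^R\delp\int_{X\times\R^R}\psi_z(v)e(\theta\cdot F_x(v))\,dz,
\]
where
\[
\psi_z(v):=\chi(H^2u/t)\,\chi_1(y/\bdel')\,\tilde\omega(t/Q,x+u/t,\boldsymbol\eta\theta)\,e\big(\theta\cdot(F-F_x)(v)\big).
\]
The function $F_x-F$ is $t^2$ times the cubic Taylor remainder of $f$ at the increment $u/t$. It therefore has bounded derivatives in $(t/H^3,u/H)$. So the derivatives of order $i$ of $\psi_z$ in $(t/H^3,u/H,y/\bdel')$ are $O((1+|\theta|)^i)$. Put $V':=H^{n+3}\prod\delta_r'$ and
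\[
T(z):=\frac1{V'}\sum_{v\in\Z^d}\psi_z\,e(\theta\cdot F_x),\qquad I_A(z):=\frac1{V'}\int\psi_z\,e(\theta\cdot F_x-A)\,dv.
\]
If $N$ is large in terms of $c$, the decay of $\tilde\omega$ lets us discard all $\theta$ outside
\[
\Omega:=\{\theta:|\theta_r|\leq Q^c/\eta_r\text{ for all }r\}\subset[-L,L]^R.
\]
Let $d^*z:=\prod_r\max(\eta_r,H^2)\,dz$ on $X\times\Omega$. Since $H^{2n}Q^RV'=Q^{n+1}\prod_r\max(\eta_r,H^2)$, it suffices to prove
\begin{equation}\label{goal}
\int\Big|T(z)-\sum_{A\in\cA}S(A)I_A(z)\Big|\,d^*z\lesssim H^{-c_2}
\end{equation}
with $c_2>0$ independent of $c$, and then to take $c$ small.

For fixed $x$, a cube of side $H^{-2}$ in $\theta$ has $d^*$-mass $\lesssim1$. Hence, for $\phi\geq0$,
\begin{equation}\label{compare}
\int\phi\,d^*z\lesssim H^{2R}\int\sup_{\theta'\in\Omega,\ |\theta'-\theta|\leq H^{-2}}\phi(x,\theta')\,dz.
\end{equation}
A partition of unity in $y$ splits $\psi_z$ into $O(V'/V_H)$ pieces to which Lemma \ref{lem weyl} applies with $h=H$. Thus
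\begin{equation}\label{TI}
|T(z)|\lesssim\beta_H(z),\qquad|I_A(z)|\lesssim\mathcal D(\theta\cdot F_x-A)^{-1/2}.
\end{equation}

\emph{Step 2: off the major arcs.} For $A\in\cA$, let $\fM(A)$ be the set of $z$ such that $x$ is $H$-good and $\|A-\theta\cdot F_x\|_{x,H}\leq H^\sigma$. These sets are disjoint by \eqref{sep}. Moving $\theta$ by $H^{-2}$ changes this norm by $O(1)$, and changes $\beta_H$ by a bounded factor, by \eqref{frame}. So \eqref{compare}, \eqref{TI} and Proposition \ref{prop minor} show that the integral of $|T|$ off $\bigcup\fM(A)$ is $\lesssim H^{-c_1}$.

Next fix $A$ and $x$. Write $\mathcal D(\theta)$ for $\mathcal D(\theta\cdot F_x-A)$, and let $\theta_1$ minimize it on $\Omega$. The rescaled Hessian of $(\theta-\theta_1)\cdot F_x$ has $\rho+2=5R$ eigenvalues of modulus $\gg H^2|\theta-\theta_1|$. By \eqref{det},
\[
\mathcal D(\theta)^2\geq\mathcal D(\theta)\mathcal D(\theta_1)\gg(1+H^2|\theta-\theta_1|)^{5R}.
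\]
If $x$ is good and $z\notin\fM(A)$, we also have $\mathcal D(\theta)\gg H^\sigma$, and so
\[
|I_A(z)|\lesssim H^{-\sigma/20}(1+H^2|\theta-\theta_1|)^{-9R/8}.
\]
For bad $x$ the same bound holds without its first factor. By \eqref{compare} and Lemma \ref{lem bad}, the integral of $|I_A|$ off $\fM(A)$ is $\lesssim H^{-\sigma/20}$. By \eqref{count}, the sum over $A$ is acceptable in \eqref{goal}.

\emph{Step 3: on the major arcs.} On $\fM(A)$ we have $|T|,|I_A|\ll1$. The coefficient of $ty$ shows that
\begin{equation}\label{arc}
|\theta-\theta_A(x)|\ll H^{\sigma-2}.
\end{equation}
So each fiber of $\fM(A)$ has $d^*$-mass $\lesssim H^{R\sigma}$.

Let $X_A$ be the set of $x\in X$ such that $|\theta_{A,r}(x)|\leq1/H$ for some $r$ with $\partial_{b_r}A\not\equiv0$. By \eqref{RC}, every linear form $\ell$ satisfies $|\ell\circ\Phi|_{2,x}\gg|\ell|$. A nonzero $\partial_{b_r}A$ has a coefficient of modulus at least $1/Y$. So Lemma \ref{lem flat} gives
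\begin{equation}\label{XA}
|X_A|\ll YH^{-1/9}.
\end{equation}
The parts of the arcs $\fM(A)$ with $x\in X_A$ therefore contribute $\lesssim H^{(R+1)\sigma-1/9}$ in total.

Now let $z\in\fM(A)$ with $x\notin X_A$. If $\delta_r>1/H$, then $|\theta_r|\leq LH^{-2}$. By \eqref{arc}, $A$ then does not involve $b_r$. In that case $y_r$ enters $\theta\cdot F_x-A$ only through $\theta_rty_r$, and $|\theta_r|Q\delta_r\leq L$. It follows that all coefficients of $\theta\cdot F_x-A$ in the variables $(t/H^3,u/H,y/\bdel')$ are $O(LH^\sigma)$.

Write the summand of $T$ as $e(A)\cdot\psi_ze(\theta\cdot F_x-A)$, and apply Poisson summation in residue classes modulo $\den A$. The zero frequency gives $S(A)I_A(z)$. The other frequencies give
\[
\ll\sum_{k\neq0}\Big(\frac{\|k\|_{x,H}}{YLH^\sigma}\Big)^{-d-20}\ll H^{-1},
\]
because the integral forms $k$ are $H^{1/10}$-separated in this norm and $YLH^\sigma\leq H^{1/20}$. Integrating over the arcs completes the proof of \eqref{goal}.
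\end{proof}

Proposition \ref{prop minor} rests on the following mean value estimates. Put $s_0:=2R/(4R+1)$, so that $2/5\leq s_0<1/2$.

\begin{proposition}\label{prop mean}
Let $X\subset U$ be compact. Let $L\geq1$ and $1\leq h\leq H$ be arbitrary, and let $\epsilon>0$ and $s_0<s<1/2$. Put $Z:=X\times[-L,L]^R$.
\begin{enumerate}
\item[(a)] $h^{2R}\int_Z\beta_h^{2s}\,dz\lesssim h^\epsilon$.
\item[(b)] $h^{2R}\int_{[-L,L]^R}\beta_h(x,\theta)\,d\theta\lesssim h^{3R/2+\epsilon}$ for every $x\in X$.
\item[(c)] Let $\cQ\subset Z$ be a box with half-sides $h^{-2}$ in $x$ and $Lh^{-2}$ in $\theta$. Then $\sup_\cQ\beta_h\lesssim\inf_\cQ\beta_h$, and
\[
H^{2R}\int_\cQ\beta_H\,dz\lesssim H^\epsilon h^{2R}\int_\cQ\beta_h\,dz.
\]
\end{enumerate}
\end{proposition}

These follow by iterating a statement of linear algebra. Fix $z_0=(x_0,\theta_0)\in X\times[-1,1]^R$, and write $\mathsf S_\theta:=\theta\cdot f''(x_0)$. Differentiating the definition of $g$, we find that its derivative at $z_0$ in the direction $z=(x,\theta)$ is $\mathsf N_{z_0}(z)g(z_0)$, where $\mathsf N_{z_0}(z)$ is given by
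\begin{equation}\label{N}
\begin{gathered}
\dot t=0,\qquad\dot u=-tx,\qquad\dot p=-t\theta,\qquad\dot y=-f''(x_0)(x,u),\\
\dot\zeta=\mathsf S_px+\mathsf S_\theta u+\theta_0\cdot f'''(x_0)(x,u,\cdot),\qquad\dot\tau=\zeta\cdot x-\theta\cdot y.
\end{gathered}
\end{equation}
For fixed $z_0$ these nilpotent matrices commute, by the symmetry of $f''$ and $f'''$. Put $M(z):=\exp\mathsf N_{z_0}(z)$ and $\gamma(s):=s(n-R+3)-2R$.

\begin{proposition}\label{prop step}
Let $E\subset\R^{2d}$ be isotropic and let $K\geq1$. Let $J(z)$ be the factor by which $D_KM(z)$ multiplies volumes in $E$. For $s_0<s<1/2$,
\[
\int_{[-1,1]^{n+R}}J(z)^{-s}\,dz\ll K^{\gamma(s)},\qquad\int_{[-1,1]^R}J(0,\theta)^{-1/2}\,d\theta\ll K^{(n-2R+3)/2},
\]
uniformly in $E$, $z_0$ and $K$.
\end{proposition}

\section{Proof of Proposition \ref{prop minor} using Proposition \ref{prop mean}}\label{sec minor}

We begin with an inverse theorem at a single scale.

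\begin{lemma}\label{lem inverse}
Let $h$ be large, let $x$ be $h$-good, and suppose that $\beta_h(x,\theta)\geq h^{-\sigma/3}$. Then there is a rational form $A$ with $\den A\leq h^{1/100}$ and $\|A-\theta\cdot F_x\|_{x,h}\ll h^{2\sigma/3}$.
\end{lemma}

\begin{proof}
Put $\xi:=h^{-2\sigma/3}$. In the basis \eqref{basis}, write $\theta\cdot F_x=\frac12\sum b_{ij}m_im_j$ with $b_{ij}=b_{ji}$. By hypothesis, there are $\gg\xi\prod N_i$ integer pairs $(\sum m_iv_i,k)$ with
\[
|m_i|\ll N_i,\qquad\Big|k\cdot v_j-\sum_im_ib_{ij}\Big|\ll1/N_j\qquad\text{for all }i,j.
\]
Here the $m_i$ determine $k$. Fix $i$ and $j$. By the pigeonhole principle we may freeze all coordinates except $m_i$. Taking differences, we find $\gg\xi P$ integers $1\leq m\leq P$ with $\|mb_{ij}\|\leq\epsilon$, where $P\asymp N_i$ and $\epsilon\asymp1/N_j=o(\xi)$.

Choose a reduced fraction $a/q$ with $q\leq2P$ and $|b_{ij}-a/q|\leq1/(2qP)$. Each such $m$ has $\|ma/q\|\leq\epsilon+1/(2q)$, so there are $O(P\epsilon+P/q)$ of them. Hence $q\ll1/\xi$, and so $\epsilon<1/(2q)$. This forces $q\mid m$ and $m|b_{ij}-a/q|\leq\epsilon$. Taking the largest $m$ gives $|b_{ij}-a/q|\ll1/(\xi N_iN_j)$.

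Define $A$ by replacing each $b_{ij}$, $i\leq j$, with its fraction. Then $\|A-\theta\cdot F_x\|_{x,h}\ll1/\xi$ and $\den A\ll\xi^{-d(d+1)/2}\leq h^{1/150}$.
\end{proof}

Let $h$ run over the numbers $2^{-i}H\geq H^\kappa/2$ with $i\geq0$. Let $\mathcal E_h$ be the set of $z\in X\times[-2L,2L]^R$ such that $x$ is $h$-bad or $\beta_h(z)<h^{-\sigma/3}$. We claim that
\begin{equation}\label{cover}
\mathfrak m\subset\bigcup_h\mathcal E_h.
\end{equation}
Suppose that $z$ lies in no $\mathcal E_h$. Lemma \ref{lem inverse} gives a form $A_h$ at every scale. The difference $A_h-A_{2h}$ has denominator $O(h^{1/50})$, and $\|A_h-A_{2h}\|_{x,h}\ll h^\sigma$. It vanishes by \eqref{sep}. So all the $A_h$ equal a single form $A$.

The smallest scale satisfies $h\leq H^\kappa$, and $B_h(x)$ contains a ball of radius $\gg1/h$. Hence $\den A\leq h$ and $|A|\ll L+h^{2+\sigma}=o(Y)$. Thus $A\in\cA$. The largest scale then shows that $z\notin\mathfrak m$, which proves \eqref{cover}.

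Now apply Proposition \ref{prop mean} with a slightly larger $X$ and with $3L$ in place of $L$. Take a grid of boxes as in (c), and let $\mathcal E_h^+$ be the union of those meeting $\mathcal E_h$. On each of them, either $\beta_h\lesssim h^{-\sigma/3}$, or $x$ stays within $O(h^{-2})$ of a bad point. Fix $s\in(s_0,1/2)$. Use (a) for the boxes of the first kind, and (b) with Lemma \ref{lem bad} for the second. This gives
\[
h^{2R}\int_{\mathcal E_h^+}\beta_h\,dz\lesssim h^{-(1-2s)\sigma/3+\epsilon}+h^{-R/10+\epsilon}\ll h^{-c_3}
\]
with $c_3=c_3(n,R)>0$. By (c), $H^{2R}\int_{\mathcal E_h}\beta_H\,dz\lesssim H^\epsilon h^{-c_3}$. Summing over $h$ proves Proposition \ref{prop minor} with $c_1=\kappa c_3/2$. \qed

\section{Proof of Proposition \ref{prop mean} using Proposition \ref{prop step}}

We first work with $\theta\in[-1,1]^R$ and an arbitrary symplectic lattice $\Gamma$. Put $\Gamma_h(z):=D_hg(z)\Gamma$. By \eqref{N}, $D_h\mathsf ND_h^{-1}=h^2\mathsf N$. Solving the linear differential equation for $g$ along a segment, we obtain
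\begin{equation}\label{ode}
D_hg(z_0+h^{-2}z)g(z_0)^{-1}D_h^{-1}=M(z)+O(h^{-2})\qquad(z\in[-1,1]^{n+R}).
\end{equation}
In particular, all covolumes in $\Gamma_h$ vary by bounded factors on a cube $\cQ$ of half-side $h^{-2}$. We claim that for such a cube
\begin{equation}\label{iter}
\int_\cQ\alpha(\Gamma_H(z))^s\,dz\ll(H/h)^{\gamma(s)+\epsilon}\int_\cQ\alpha(\Gamma_h(z))^s\,dz.
\end{equation}

Fix a large integer $K$, and let $z_0$ be the center of $\cQ$. Then $\Gamma_{Kh}(z_0+h^{-2}z)=\mathsf g_z\Gamma_h(z_0)$, where $\mathsf g_z=D_K(M(z)+O(h^{-2}))$ is symplectic. Let $C_K\geq1$ bound the norms of all exterior powers of $\mathsf g_z^{\pm1}$, and fix $0<\varpi<C_K^{-2}$. For a lattice subspace $E$ of dimension $l$, put
\[
a(E):=\varpi^{l(2d-l)}/\cov E,\qquad\tilde\alpha:=\max_Ea(E)\asymp_K\alpha.
\]
If neither of $E,E'$ contains the other, then \eqref{cov} gives
\[
a(E)a(E')\leq\varpi^2a(E\cap E')a(E+E')\leq\varpi^2\tilde\alpha^2.
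\]
So the subspaces of $\Gamma_h(z_0)$ with $a(E)>\varpi\tilde\alpha$ form a chain, with at most $2d+1$ members.

Suppose that $\mathsf g_zE$ attains the maximum for $\mathsf g_z\Gamma_h(z_0)$. By \eqref{cov}, so does $\mathsf g_zE^\perp$. By the choice of $\varpi$, both $E$ and $E^\perp$ belong to the chain. Hence one of them is isotropic. If $h$ is large in terms of $K$, then $\mathsf g_z$ multiplies volumes in any isotropic subspace by at least half the corresponding $J(z)$. Apply Proposition \ref{prop step} to each isotropic member of the chain, and use the remark after \eqref{ode}. This gives
\[
\int_\cQ\tilde\alpha(\Gamma_{Kh}(z))^s\,dz\leq C_0K^{\gamma(s)}\int_\cQ\tilde\alpha(\Gamma_h(z))^s\,dz,
\]
with $C_0$ independent of $K$ and $\varpi$. Choose $K$ with $K^\epsilon\geq C_0$. Subdivide $\cQ$ into cubes of half-side $(Kh)^{-2}$ and iterate. Bounded ranges of scales at either end cost only a constant, so \eqref{iter} follows.

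The same argument with $x$ fixed, using the second bound of Proposition \ref{prop step}, gives
\begin{equation}\label{iter2}
\int_{[-1,1]^R}\alpha(\Gamma_h(x,\theta))^{1/2}\,d\theta\ll h^{(n-2R+3)/2+\epsilon}\alpha(\Gamma)^{1/2}.
\end{equation}

For general $L$, let $\Sigma(v,k):=(L^{1/2}v,L^{-1/2}k)$. Then $g(x,L\theta)=\Sigma^{-1}g(x,\theta)\Sigma$, and $\Sigma$ commutes with $D_h$. Take $\Gamma=\Sigma\Z^{2d}$. Then $V_h\beta_h(x,L\theta)^2$ and $\alpha(\Gamma_h(x,\theta))$ agree up to a factor $L^{O(1)}$. Part (a) follows from \eqref{iter} started at a bounded scale, and part (b) from \eqref{iter2}. The first claim of (c) follows from \eqref{ode}. For the second, use \eqref{iter} with $s$ close to $1/2$, together with the trivial bounds $1\leq\alpha\ll(LH)^{O(1)}$. \qed

\section{Proof of Proposition \ref{prop step}}\label{sec step}

Let $l:=\dim E\leq d$. Put $E_z:=M(z)E$ and $E_x:=E_{(x,0)}$. Let $\mathcal P$, $\mathcal V$ and $\cZ$ be the coordinate subspaces of the variables $p$, $(t,p)$ and $(\zeta,\tau)$ respectively. Let $e_t$ be the unit vector in the direction $t$, and put $\Delta(z):=\dist(e_t,E_z)$. For a subspace $G\subset E_x$, define on $G$
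\[
\Psi_\theta v:=(y,\ \zeta+\mathsf S_\theta u,\ \tau-\theta\cdot y),\qquad P_G(\theta):=\det(I+K^4\Psi_\theta^*\Psi_\theta)^{1/2}.
\]
Thus $\Psi_\theta v$ lists the coordinates of $M(0,\theta)v$ that $D_K$ expands.

\begin{lemma}\label{lem J}
We have $J(z)\gg\max(K^{-2},\Delta(z))\,K^{-l}P_{E_x}(\theta)$.
\end{lemma}

\begin{proof}
On $E_z$, consider the quadratic form $\mathcal N:=t^2+|(u,p)|^2+K^4|(y,\zeta,\tau)|^2$. Its determinant is $\asymp P_{E_x}(\theta)^2$. We have $|D_Kv|^2\geq K^{-2}\mathcal N'(v)$, where $\mathcal N':=\mathcal N-(1-K^{-4})t^2$. The perturbation has rank at most one, so $\det\mathcal N'/\det\mathcal N=\min\mathcal N'/\mathcal N$. This is $\gg\max(K^{-4},\Delta^2)$, because $\mathcal N(v)-t^2\geq|v-te_t|^2\geq\Delta^2t^2$.
\end{proof}

\begin{lemma}\label{lem rep}
Let $\mathcal W\subset\mathcal V$ have dimension $m$, and suppose that $\dist(v,\mathcal W)\geq\mu|v|$ on $G$, where $0\leq\mu\leq1$. Let $\theta_1$ minimize $P_G$ on $[-1,1]^R$, and put $\Lambda:=1+K^2|\theta-\theta_1|$. Then
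\[
P_G(\theta)\gg\mu^{m/2}\Lambda^{(\dim G+m+\rho-d)/2}.
\]
\end{lemma}

\begin{proof}
Let $G'$ consist of the $v\in G$ such that $(t,p)\in\mathcal W$ and $u$ lies in the span of the $\rho$ leading eigenvectors of $\mathsf S_{\theta-\theta_1}$. These are $(R+1-m)+(n-\rho)$ linear conditions, so $\dim G'\geq\dim G+m+\rho-d$. On $G'$,
\[
|\Psi_\theta v|+|\Psi_{\theta_1}v|\gg|\theta-\theta_1|\,|(u,y,\zeta,\tau)|=|\theta-\theta_1|\dist(v,\mathcal W).
\]
The eigenvalues of $\dist(v,\mathcal W)^2$ on $G'$ are at least $\mu^2$, and at most $m$ of them differ from $1$. By \eqref{det}, $P_G(\theta)^4\geq P_G(\theta)^2P_G(\theta_1)^2\gg\mu^{2m}\Lambda^{2\dim G'}$.
\end{proof}

Since $\Lambda\ll K^2$, we may replace $l$ by any larger number in a lower bound containing $K^{-l}\Lambda^{l/2}$. Take $G=E_x$ and $\mathcal W=0$, and recall that $\rho\geq3R$. The two lemmas give
\[
J\gg K^{-d-2}\Lambda^{\rho/2}\geq K^{3R-d-2}|\theta-\theta_1|^{3R/2}.
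\]
This proves the second bound of the proposition.

By compactness, it suffices to prove the first bound uniformly near each given pair $(z_0,E)$. For the given pair, put
\[
\nu:=\dim u(E\cap\{t=0\})-(n-\rho),\qquad k:=\dim(E\cap\cZ).
\]
We keep these two integers fixed when the pair is perturbed. The following rank bounds persist under small perturbations.
\begin{enumerate}
\item[(R1)] For each unit $\pi\in\R^R$, the linear form $v\mapsto\pi\cdot y(M(z)v)$ on $E$ has rank at least $\nu$ as a function of $x$.
\item[(R2)] For each unit $v\in\mathcal V$, the map $x\mapsto M(-z)v\bmod E$ has rank at least $\rho-\max(\nu,k)$. For $v=e_t$ it has rank at least $\rho-\nu$.
\end{enumerate}
For (R1), note that on $E\cap\{t=0\}$ the form equals $\pi\cdot y-x\cdot\mathsf S_\pi u$. For (R2), suppose first that $t(v)\neq0$. The derivative in the direction $\dot x$ then has coordinates $t=0$ and $u=t(v)\dot x$. So its rank modulo $E$ is at least $n-(\nu+n-\rho)$. If $t(v)=0$, the derivative lies in $\cZ$ and has $\zeta=-\mathsf S_p\dot x$. So its rank modulo $E$ is at least $\rho-k$.

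The projection of $E\cap\{t=0,u=0\}$ to the $(y,p)$ variables has isotropic image and kernel $E\cap\cZ$. Hence
\begin{equation}\label{dim}
l\leq n-\rho+\nu+R+k+1.
\end{equation}
Note also that $s>s_0$ is equivalent to $s(n-\rho)<\gamma(s)$. There are three cases.

\smallskip\emph{Case 1: $\nu\geq2R$.} Let $\lambda(x)$ be the minimum, over unit $\pi\in\R^R$, of the norm of $\pi\cdot y$ on $E_x$. By (R1) and Lemma \ref{lem rank}, $\int\lambda^{-a}\,dx\ll1$ for $0\leq a<R+1$.

The symplectic product of $\pi\in\mathcal P$ with $v$ is $\pm\pi\cdot y(v)$, and $E_x$ is isotropic. Hence
\begin{equation}\label{angle}
\dist(\pi,E_x)\geq\lambda|\pi|\qquad(\pi\in\mathcal P).
\end{equation}
Equivalently, $\dist(v,\mathcal P)\geq\lambda|v|$ on $E_x$. Assume $\lambda>0$, and take $G:=E_x\cap\{y=0\}$, which has dimension $l-R$. Factoring the Gram determinant along $G$, and using Lemma \ref{lem rep} with $\mathcal W=\mathcal P$, we get
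\[
P_{E_x}(\theta)\geq(K^2\lambda)^RP_G(\theta)\gg K^{2R}\lambda^{3R/2}\Lambda^{(l+\rho-d)/2}.
\]
Next, $\Delta(z)$ is comparable to the distance from $E_x$ to the point $(t,p)=(1,\theta)$ of $\mathcal V$. Let $\theta_2\in[-1,1]^R$ minimize this distance. By \eqref{angle}, $\Delta\gg\lambda|\theta-\theta_2|$. Put $\Lambda_2:=1+K^2|\theta-\theta_2|$. Lemma \ref{lem J} and $l\leq d$ now give
\[
J\gg\lambda^{1+3R/2}K^{-(n-R+3)}\Lambda^{\rho/2}\Lambda_2.
\]
Since $s(\rho/2+1)=5Rs/2>R$, we have $\int\Lambda^{-s\rho/2}\Lambda_2^{-s}\,d\theta\ll K^{-2R}$. Since $s(1+3R/2)<R+1$, the integral in $x$ is bounded. Thus $\int J^{-s}\,dz\ll K^{\gamma(s)}$.

\smallskip\emph{Case 2: $\nu\leq2R-1$ and $k\leq R$.} Let $\mu(x)$ be the minimum of $\dist(v,E_x)$ over unit $v\in\mathcal V$. The rank in (R2) is at least $3R-1$. So $\int\mu^{-a}\,dx\ll1$ for $0\leq a<2R-1$. We have $\Delta\gg\mu$, and $l\leq n-\rho+4R$ by \eqref{dim}. Lemmas \ref{lem J} and \ref{lem rep}, with $G=E_x$ and $\mathcal W=\mathcal V$, give
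\[
J\gg\mu^{(R+3)/2}K^{-l}\Lambda^{(l-n+\rho)/2}\gg\mu^{(R+3)/2}K^{-(n-\rho)}|\theta-\theta_1|^{2R}.
\]
Since $2Rs<R$ and $s(R+3)/2<2R-1$, we obtain $\int J^{-s}\,dz\ll K^{s(n-\rho)}$.

\smallskip\emph{Case 3: $\nu\leq2R-1$ and $k\geq R+1$.} Put $i:=\max(0,\lceil\nu/2\rceil)\leq R$. Let $\Pi_z$ be the orthogonal projection onto $M(z)(E\cap\cZ)\subset\cZ$. We keep $\Pi_z$ fixed when $(z_0,E)$ is perturbed. Then $\Pi_z|_{E_z}$ has $k$ singular values $\asymp1$, and its kernel $G_z$ varies smoothly.

Let $\lambda(z)$ be the minimum, over unit $\pi\in\R^i$, of the norm of $\pi\cdot(y_1,\dots,y_i)$ on $G_z$. If $i=0$, put $\lambda:=1$. For the unperturbed pair, $M(z)$ identifies $E/(E\cap\cZ)$ with $G_z$, and $y$ vanishes on $\cZ$. So (R1) holds for this family of forms too. If $i\geq1$, then $\nu-i+1\geq i$. Lemma \ref{lem rank} therefore gives $\int\lambda^{-2si}\,dz\ll1$, uniformly near the given pair. Likewise $\int\Delta^{-2s}\,dz\ll1$, by (R2) and $\rho-\nu\geq2$.

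The map $(y_1,\dots,y_i,\Pi_z)$ on $E_z$ depends only on the coordinates $(y,\zeta,\tau)$, and the product of its $i+k$ singular values is $\gg\lambda^i$. Hence $P_{E_x}(\theta)\gg K^{2i+2k}\lambda^i$. By \eqref{dim}, $l-2i-2k\leq n-\rho$. Lemma \ref{lem J} gives $J\gg\Delta\lambda^iK^{-(n-\rho)}$. The Cauchy--Schwarz inequality yields $\int J^{-s}\,dz\ll K^{s(n-\rho)}$. \qed

\section{Proof of Theorems \ref{thm bound} and \ref{thm beyond}}\label{sec series}

We have to bound the terms $A\neq0$ in Theorem \ref{thm main}. We keep the notation of Section \ref{sec overview}.

\begin{lemma}\label{lem jets}
There is $c_0>0$ with the following property. If $A\neq0$ is a real quadratic form, $x\in X$ and $|\varphi_A|_{4,x}\leq c_0|A|$, then $|A|\ll|\theta_A(x)|$ and $\rank A\geq5R$.
\end{lemma}

\begin{proof}
Normalize $|A|=1$, and put $\theta:=\theta_A(x)$. In adapted coordinates, write
\[
A=\theta\cdot F_x+A_1(t,u)+\ell(u)\cdot y+A_2(y),
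\]
where $A_1,A_2$ are quadratic and $\ell:\R^n\to\R^R$ is linear. Let $f_{[i]}$ be the Taylor term of $f$ at $x$ of degree $i$. We have $\varphi_A(x+u)=A(1,u,f_{[2]}(u)+f_{[3]}(u)+\cdots)$. The terms of degree at most $2$, of degree $3$, and of degree $4$ give in turn
\[
|A_1|\ll c_0,\qquad|\ell\cdot f_{[2]}|\ll c_0+|\theta|,\qquad|A_2\circ f_{[2]}|\ll c_0+|\theta|+|\ell|.
\]

The map $\ell\mapsto\ell\cdot f_{[2]}$ is injective. Otherwise, change basis in $\R^R$ so that $\ell_1\neq0$ and the nonzero $\ell_r$ are independent. The first component of $f_{[2]}$ then vanishes on $\{\ell_2=\dots=\ell_R=0\}$, so it has rank at most $2R-2<\rho$. The map $A_2\mapsto A_2\circ f_{[2]}$ is also injective. Indeed, the critical set of $f_{[2]}$ has dimension at most $n-\rho+R-1<n$, so the image of $f_{[2]}$ has an interior point. By compactness, $|\ell|+|A_2|\ll c_0+|\theta|$. For small $c_0$ this forces $|\theta|\gg1$.

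Now restrict $y$ to $\R\theta$, and $u$ to the span of the $\rho$ leading eigenvectors of $\theta\cdot f''(x)$. On this space of dimension $5R$, a shear in $t$ takes $A-A_1$ to $\theta\cdot F_x$, whose determinant is $\gg1$ in modulus. So $A$ is nondegenerate there if $c_0$ is small.
\end{proof}

Let $\cA(x)$ be the set of nonzero $A\in\cA$ with $|\varphi_A|_{4,x}\leq H^{-1/81}$.

\begin{lemma}\label{lem series}
For $x\in X$, $r>0$ and $0<\lambda\leq1$,
\[
\sum_{\substack{A\in\cA(x)\\|\theta_A(x)|\leq r,\ |S(A)|\leq\lambda}}|S(A)|\ll r^R\lambda^{1/5}.
\]
Also $|S(A)|^2\leq2/\den A$ for every rational $A$.
\end{lemma}

\begin{proof}
For a rational form $D$ with Hessian $D''$, let $\iota(D)$ be the index in $\Z^d$ of the lattice $\{v\in\Z^d:D''v\in\Z^d\}$. By Weyl differencing, the mean of $e(D+\ell)$ over $\Z^d$ has modulus at most $\iota(D)^{-1/2}$, for every rational linear $\ell$. The form $2\iota(D)D$ is integral, which gives the last claim.

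Let $A\neq A'$ lie in $\cA(x)\cup\{0\}$, and put $D:=A-A'$. Since $|D|\geq Y^{-2}$, Lemma \ref{lem jets} applies to $D$. So $D''$ has an invertible $5R\times5R$ submatrix $D_1$ with $|\det D_1|\ll|\theta_D(x)|^{5R}$. Fix the coordinates of $v$ outside the columns of $D_1$. The condition $D''v\in\Z^d$ confines the others to a coset of $D_1^{-1}\Z^{5R}$. Hence $\iota(D)^{-1}\leq|\det D_1|$. Now $S(A)\overline{S(A')}$ is the mean of $e(A(v+v')-A'(v))$ over $v$ and $v'$. Averaging first in $v$, we get
\[
|S(A)S(A')|\ll|\theta_A(x)-\theta_{A'}(x)|^{5R/2}.
\]
Thus the points $\theta_A(x)$ with $|S(A)|\geq\lambda'$, together with $\theta_0(x)=0$, are $\gg(\lambda')^{4/(5R)}$-separated. The number of such $A\neq0$ with $|\theta_A(x)|\leq r$ is therefore $O(r^R(\lambda')^{-4/5})$. Sum over dyadic $\lambda'\leq\lambda$.
\end{proof}

Put $\eta:=Q\delta_{\min}$. The substitution $v=Qt\Phi(x)+(0,0,\bdel y)$ gives
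\[
\int We(-A)\,dv=\delp Q^{n+1}\int\mathcal I_A(x)\,dx,
\]
where
\[
\mathcal I_A(x):=\iint t^n\omega(t,x,y)\,e\big(-Q^2t^2\varphi_A(x)-t\,\theta_A(x)\cdot\boldsymbol\eta y-A(0,0,\bdel y)\big)\,dt\,dy.
\]
If $|\varphi_A(x)|>1/H$, then integration by parts in $t$ gives $\mathcal I_A(x)\ll1/Q$. If $x\notin X_A$, then for each $r$ either $\theta_{A,r}(x)=0$ or $|\theta_{A,r}(x)|>1/H$. In the latter case the $y_r$-derivative of the phase is $\asymp\eta_r|\theta_{A,r}(x)|$, and the second derivative is no larger. So $\mathcal I_A(x)\ll(1+\eta|\theta_A(x)|)^{-R-1}$ off $X_A$. Finally, by Lemma \ref{lem flat}, the $x$ with $|\varphi_A(x)|\leq1/H$ and $A\notin\cA(x)$ have measure $O(YH^{-1/81})$.

Combining these facts with \eqref{count}, \eqref{XA} and Theorem \ref{thm main}, we obtain
\begin{equation}\label{smooth}
\Big|\sum_{v\in\Z^d}W-\int W\Big|\ll\|\omega\|_{C^N}\,\delp Q^{n+1}(Q^{-c}+\mathfrak S),
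\end{equation}
where, with $x$ running over the projection of $\operatorname{supp}\omega$,
\[
\mathfrak S:=\int\sum_{A\in\cA(x)}\frac{|S(A)|}{(1+\eta|\theta_A(x)|)^{R+1}}\,dx.
\]
We bound $\mathfrak S$ in three ways.

\begin{enumerate}
\item In general $\mathfrak S\ll\eta^{-R}$, by Lemma \ref{lem series} and a dyadic decomposition in $|\theta_A|$.

\item Suppose that $\eta\geq\eta_0$, and that $\{\varphi_A=0\}$ is null for every rational $A\neq0$. By Lemma \ref{lem series}, the terms with $|\theta_A|>r$ or $|S(A)|\leq\lambda$ contribute $O_{\eta_0}(r^{-1}+\lambda^{1/5})$. The remaining forms have $|A|\ll r$ and $\den A\leq2\lambda^{-2}$, so they lie in a finite set independent of $Q$. For each of them, $|\{x:A\in\cA(x)\}|\to0$. Hence $\mathfrak S\to0$ as $Q\to\infty$.

\item Under \eqref{DC}, every nonzero $A\in\cA$ has $|\varphi_A|_{k,x}\gg Y^{-2k-1}$ on $\operatorname{supp}w$. Take $\kappa$ small in terms of $k$ and $d$. By Lemma \ref{lem flat}, $A\in\cA(x)$ only on a set of measure $O(YH^{-3^{-k-4}})$ there. So $\mathfrak S\ll Q^{-c}$, after decreasing $c$.
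\end{enumerate}

\subsubsection*{Concluding the proofs}
The difference $\fN(Q,\bdel)-\fN(Q/2,\bdel)$ equals $\sum_vW(v)$ for the weight
\[
\omega=1_{(1/2,1]}(t)\,w(x)\,1_{[-1,1]^R}(y).
\]
Replace each $\delta_r$ by $\max(\delta_r,1/Q)$, take a smooth majorant of $\omega$, and apply \eqref{smooth} with (1). Summing over dyadic ranges of $q$ proves \eqref{bound}, since $n\geq R$.

For the asymptotics, take smooth majorants and minorants of $\omega$ with transition regions of width $\epsilon$ in $t$ and $y$. By \eqref{smooth}, the count for one dyadic range has relative error
\[
O\big(\epsilon+\epsilon^{-N}(Q^{-c}+\mathfrak S)\big).
\]
By \eqref{bound}, the denominators $q\leq Q/P$ contribute $O(P^{-1}(1+1/\eta)^R\delp Q^{n+1})$ for any $P\geq1$. For Theorem \ref{thm bound}, use (1) with $P=\eta^{1/2}$ and $\epsilon$ a small negative power of $\eta$. For Theorem \ref{thm beyond}(i), use (2), and let $Q\to\infty$ before letting $\epsilon\to0$ and $P\to\infty$. For Theorem \ref{thm beyond}(ii), use (3) with $\eta\geq Q^{-c/(8R)}$, $P=Q^{c/4}$ and $\epsilon$ a small negative power of $Q$.

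It remains to prove the converse in Theorem \ref{thm beyond}(i). Suppose that $\varphi_A=0$ on an open set, with $A\neq0$ integral. By Lemma \ref{lem jets}, after relabelling we can choose $w$ supported in this set so that $|\theta_{A,1}|\gg1$ on its support. For a point $v$ that is counted, put $y:=b-qf(a/q)$. Then
\[
A(v)=q\,\theta_A(a/q)\cdot y+O(|y|^2).
\]
If $|y|\ll\epsilon/Q$ with $\epsilon$ small, this integer vanishes, and so $|y_1|\ll\sum_{r\geq2}|y_r|$. Take $\delta_r=\epsilon^2/Q$ for $r\geq2$. Then $\fN$ has the same value at $\delta_1=\epsilon/Q$ and at $\delta_1=2\epsilon/Q$, while $\fN_0$ doubles. \qed

\section{Proof of Theorem \ref{thm sharp}}\label{sec sharp}

Put $m:=\RH(n/2)$. By the integral form of the Hurwitz--Radon theorem \cite{GP}, there are integer matrices $E_1,\dots,E_m$ of size $n/2$ such that $E_j:=\sum j_rE_r$ satisfies $E_j^TE_j=(j\cdot j)I$.

In each example the $f_r$ are integral quadratic forms, and $w=1$ on $[0,1]^n$. Let $\varrho(q)$ be the number of $a\bmod q$ with $f(a)\equiv0\pmod q$. Then $\fN(Q,0)\geq\sum_{q\leq Q}\varrho(q)$, and
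\[
\varrho(q)=q^{n-R}\sum_{j\bmod q}G_q(j),\qquad G_q(j):=q^{-n}\sum_{a\bmod q}e(j\cdot f(a)/q).
\]
To obtain examples in an arbitrarily small ball, multiply $f$ by a large integer and restrict $q$ to its multiples. Note that for $R\geq2$ and a prime $p\equiv1\pmod4$, there are $\gg p^{R-1}$ nonzero $j\in\mathbb F_p^R$ with $j\cdot j=0$.

\smallskip(a) Take $f_r(x',x''):=x'\cdot E_rx''$ on $\R^{n/2}\times\R^{n/2}$. This satisfies \eqref{CC}, and
\[
G_q(j)=q^{-n/2}\#\{a''\bmod q:E_ja''\equiv0\}\geq0.
\]
For a given $q$, the count is unchanged if we replace $\delta_r$ by $\tilde\delta_r:=\max(\delta_r,1/(2q))$. It is therefore at least
\[
\sum_{a\bmod q}\prod_r\big(1-\|f_r(a)/q\|/\tilde\delta_r\big)_+.
\]
The tent functions have nonnegative Fourier coefficients, so this is at least $q^n\prod\tilde\delta_r$. Summing over $q$ proves (a).

\smallskip(b) The pairs in question are $(4,2)$, $(8,3)$, $(16,5)$ and $(32,9)$. All have $R\leq m$, so we may use the same $f$. If $p\mid q$ and $j\cdot j\equiv0\pmod p$, then $E_j^TE_j\equiv0$, so $E_j$ has rank at most $n/4$ modulo $p$. Hence $G_q(qj/p)=G_p(j)\geq p^{-n/4}=p^{1-R}$. It follows that
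\[
\varrho(q)\gg q^{n-R}\,\#\{p\mid q:p\equiv1\ (\mathrm{mod}\ 4)\}.
\]
Summing over $q$ proves (b).

\smallskip(c) For $n=R=2$, take $f=(x_1^2-x_2^2,2x_1x_2)$, as in \cite{HSW}. Then $\varrho(k^2)\geq k^2$, so $\fN(Q,0)\gg Q^{3/2}$.

In all other cases $R\geq3$. Let $P_1,\dots,P_R$ be any $R$ of the $m+1$ symmetric matrices
\[
\begin{pmatrix}0&E_r\\E_r^T&0\end{pmatrix}\quad(1\leq r\leq m),\qquad\begin{pmatrix}I&0\\0&-I\end{pmatrix}.
\]
Put $f_r(x):=x\cdot P_rx$ and $P_j:=\sum j_rP_r$. Then $P_jP_k+P_kP_j=2(j\cdot k)I$, so \eqref{CC} holds.

Let $p\equiv1\pmod4$ be prime, and let $j\in\mathbb F_p^R$ be nonzero. There is $k$ with $j\cdot k=0$ and $k\cdot k=1$. Indeed, if $j\cdot j\neq0$, then $j^\perp$ is nondegenerate of dimension at least $2$. If $j\cdot j=0$, then $j^\perp$ contains a nondegenerate space of dimension $R-2$ and discriminant $-1$, which is a square.

The matrix $P_k$ is a symmetric involution that anticommutes with $P_j$. Its two eigenspaces are therefore complementary and totally isotropic for $a\cdot P_ja$. So this form is bilinear in the two components of $a$, and $G_p(j)=p^{-\rank(P_j)/2}>0$. If $j\cdot j=0$, then $P_j^2=0$, so $G_p(j)\geq p^{-n/4}$. Hence $\varrho(p)\gg p^{3n/4-1}$. Summing over such primes $p\leq Q$ proves (c). \qed

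\end{document}
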